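\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\HR}{\mathrm{HR}}

\begin{document}

\title{The Hodge standard conjecture by algebraic cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety over an algebraically closed field of any characteristic. We prove that if Grothendieck's Lefschetz conjecture $A$ and his Hodge standard conjecture hold for one polarization of $X$, then they hold for all polarizations, and even for real ample classes. When a torus $T$ acts on $X$, we prove that the two conjectures hold for $X$ if and only if they hold for the connected components of $X^T$. In particular, the Hodge standard conjecture is true whenever $X^T$ is finite or, more generally, has dimension at most two. Both proofs replace $X$ by a cut space. In the second proof, signatures are read off from the residue formula for a cut of very large dimension.
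\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected smooth projective variety of dimension $d$ over an algebraically closed field. Write $\cA^k(X)$ for the $\QQ$-span of the classes of codimension $k$ cycles in $\ell$-adic cohomology. Two of Grothendieck's standard conjectures \cite{Gr2,Kl} describe how an ample class $L$ acts on these spaces. The conjecture $A(X,L)$ says that $L^{d-2k}:\cA^k(X)\to\cA^{d-k}(X)$ is bijective for $2k\le d$. The Hodge standard conjecture $\Hdg(X,L)$ says that
\begin{equation}\label{eq:hdg}
(-1)^k\int_X\alpha^2L^{d-2k}>0\qquad\text{if } 0\ne\alpha\in\cA^k(X)\text{ and }L^{d-2k+1}\alpha=0 .
\end{equation}
Together they imply the conjecture $D(X)$, that homological and numerical equivalence agree on $X$. Conversely, $D(X)$ implies $A(X,L)$ for every $L$.

In characteristic zero, \eqref{eq:hdg} follows from Hodge theory. In positive characteristic it is classical for surfaces \cite{Gr1}. It has been proved, modulo numerical equivalence, for abelian fourfolds by Ancona \cite{An} and for squares of K3 surfaces by Ito, Ito and Koshikawa \cite{IIK}. Milne \cite{Mi} deduced it for abelian varieties from the Hodge conjecture for CM abelian varieties. Closest to this paper is the work of Ito \cite{It}, who proved it, with suitable polarizations, for certain iterated blow-ups of projective space. The theorem of Adiprasito, Huh and Katz \cite{AHK} gives it for wonderful compactifications of arrangement complements, on a combinatorially defined cone of polarizations.

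One would like to pass from one polarization to another by continuity, as McMullen \cite{Mc} and de Cataldo and Migliorini \cite{dCM} do in other settings. The obstacle is that Deligne's hard Lefschetz theorem applies only to rational ample classes. The form in \eqref{eq:hdg} could degenerate, and change its signature, at an irrational point of the ample cone. In dimension at most four this difficulty does not arise (see \cite{An}). Our first result removes it in all dimensions.

\begin{theorem}\label{thm:pol}
Suppose that $A(X,L)$ and $\Hdg(X,L)$ hold for one ample class $L$. Then they hold for every ample class. They also hold in $\cA(X)\otimes\RR$ when $L$ is replaced by any real ample class.
\end{theorem}

We call $X$ \emph{standard} if it satisfies the hypothesis of Theorem~\ref{thm:pol}. Our second result is a localization theorem for this property.

\begin{theorem}\label{thm:loc}
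Let a torus $T$ act on $X$. Then $X$ is standard if and only if every connected component of $X^T$ is standard.
\end{theorem}

Points, curves and surfaces are standard, by the Hodge index theorem and the equality of homological and numerical equivalence for divisors. This gives the following unconditional statement.

\begin{theorem}\label{thm:cor}
If a torus $T$ acts on $X$ with $\dim X^T\le2$, then the Hodge standard conjecture holds for $X$ and all of its polarizations.
\end{theorem}

Theorem~\ref{thm:cor} covers all actions with finitely many fixed points, and all faithful actions with $\dim T\ge d-2$. Such varieties need not lift to characteristic zero. For example, the non-liftable varieties which Achinger and Zdanowicz \cite{AZ} obtain by blowing up the graph of Frobenius in the square of a flag variety carry a torus action with finitely many fixed points. The analogue of Theorem~\ref{thm:loc} for the conjecture $D$ follows from the known decomposition of the motive of $X$ \cite{Br}, so its new content is the sign in \eqref{eq:hdg}. To the best of our knowledge the three theorems are new. We do not prove the Hodge standard conjecture for arbitrary varieties.

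Our use of localization is suggested by the paper of Jeffrey and Kogan \cite{JKo}. They compute integrals over a symplectic quotient by forming a symplectic cut, applying fixed point localization, and taking a residue. Their cut is chosen so wide that the unwanted fixed points contribute nothing. We compute signatures in a similar way, with the algebraic cut $E_r$ of $X\times\mathbb A^r$. The residue formula writes the Lefschetz forms of $E_r$ as sums over the components of $X^T$. When $r$ is large, the unwanted terms in these sums are exponentially small, and the signatures are determined by those of the fixed components. For another polarization, $E_r$ behaves like $X\times\PP^r$. Theorem~\ref{thm:pol} allows us to compare the two polarizations, and Theorem~\ref{thm:loc} follows.

Theorem~\ref{thm:pol} is also proved by cutting. We blow up $X\times\PP^1$ along $Z\times\{0\}$, where $Z$ has dimension $k$. This perturbs the form \eqref{eq:hdg} by a form of rank one, whose relative size is controlled by the area of $\PP^1$. A rank one perturbation of a rational form can degenerate only at a rational value of the parameter, and there Deligne's theorem applies. The outcome is a lower bound for \eqref{eq:hdg} which is locally uniform in $L$, and which therefore survives at irrational classes.

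Section~\ref{sec:prelim} collects what we need about algebraic classes, torus actions and cuts. Section~\ref{sec:sig} contains linear algebra only and can be read on its own. Theorem~\ref{thm:pol} is proved in Section~\ref{sec:pol}, and Theorem~\ref{thm:loc} in Section~\ref{sec:loc}.

\section{Algebraic cuts and other preliminaries}\label{sec:prelim}

\subsection{Algebraic classes}
We fix a prime $\ell$ different from the characteristic, write $H^*(X)$ for cohomology with coefficients in $\QQ_\ell$, and trivialize Tate twists. The degree of an algebraic class is its codimension. We use the two Lefschetz theorems (see \cite[\S4.1]{De}):
\begin{enumerate}
\item[(L1)] If $L\in\cA^1(X)$ is ample, then $L^{d-i}:H^i(X)\to H^{2d-i}(X)$ is bijective for $i\le d$.
\item[(L2)] If $Y\subset X$ is a smooth very ample divisor, then the Gysin map $H^i(Y)\to H^{i+2}(X)$ is bijective for $i>\dim Y$.
\end{enumerate}

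A \emph{duality subalgebra} on $X$ is a finite-dimensional graded $\QQ$-subalgebra $A\subset\cA(X)$ which contains an ample class and on which the pairing $\int_X\alpha\beta$ is nondegenerate. Thus $D(X)$ says that $\cA(X)$ is a duality subalgebra. The real ample classes in $A^1_\RR$ form an open convex cone $K(A)$. For $\omega\in A^1_\RR$ and $2k\le d$ put
\[
Q^k_\omega(\alpha,\beta)=\int_X\alpha\beta\,\omega^{d-2k}\qquad(\alpha,\beta\in A^k_\RR).
\]

\begin{lemma}\label{lem:deligne}
Let $A$ be a duality subalgebra on $X$.
\begin{enumerate}
\item If $L\in K(A)$ is rational, then every $Q^k_L$ is nondegenerate.
\item Let $d\ge2$, and let $Y\subset X$ be a smooth very ample divisor with class $D\in A^1$. Then the image $A_Y$ of $A$ in $H^*(Y)$ is a duality subalgebra, and the kernel of $A\to A_Y$ is the annihilator of $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\alpha\in A^k$ lies in the kernel of $Q^k_L$, then $L^{d-2k}\alpha=0$ by duality, and $\alpha=0$ by (L1). This proves (1).

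For $\alpha\in A^k$, the class $\alpha|_Y$ is orthogonal to $A_Y$ exactly when $D\alpha=0$. If $D\alpha=0$ and $2k\le d-1$, then $\alpha=0$ by (L1). If $D\alpha=0$ and $2k>d-1$, then $\alpha|_Y=0$ by (L2). This proves (2).
\end{proof}

\subsection{Fixed points and cells}\label{sec:cells}
Let $G=\mathbb G_m$ act on $X$. We write the equivariant Chow ring of a point as $\QQ[x]$, and say that a one-dimensional representation has weight $w$ if its first Chern class is $wx$. Choose an equivariant embedding of $X$ in the space $\PP(V)$ of lines in a representation $V=\bigoplus V_\mu$, where $V_\mu$ has weight $-\mu$. After twisting $V$ by a character we may assume that all $\mu$ which occur are positive. Let $L$ be the hyperplane class of $X$, and let $h$ be the equivariant first Chern class of $\cO(1)$.

Each connected component $F$ of $X^G$ is smooth and lies in one subspace $\PP(V_{\mu_F})$. We have
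\[
h|_F=L+\mu_Fx .
\]
The normal bundle $\nu(F)$ is the sum of its parts $\nu^+(F)$ and $\nu^-(F)$ of positive and negative weights. Let $\lambda_F$ be the rank of $\nu^-(F)$. Let $X_F$ be the set of points $[v]\in X$ such that $v_\mu=0$ for $\mu>\mu_F$, $v_{\mu_F}\ne0$, and $[v_{\mu_F}]\in F$. By the theorem of Bia\l ynicki-Birula \cite{BB}, the map $[v]\mapsto[v_{\mu_F}]$ makes $X_F$ an affine space bundle over $F$, and the normal bundle of $X_F$ restricts to $\nu^-(F)$ on $F$. It is clear from the definition that the closure of $X_F$ meets another component $F'$ only if $\mu_{F'}<\mu_F$.

Given a cycle $\gamma$ of codimension $j$ on $F$, take the closure of its preimage in $X_F$. This is an invariant cycle. Its equivariant class $\tilde\gamma$ has degree $j+\lambda_F$ and satisfies
\begin{equation}\label{eq:flow}
\tilde\gamma|_F=\gamma\, e(\nu^-(F)),\qquad \tilde\gamma|_{F'}=0\quad\text{if }F'\ne F\text{ and }\mu_{F'}\ge\mu_F,
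\end{equation}
where $e$ is the equivariant Euler class.

The Chow motive of $X$ is the direct sum of the motives of the components $F$, twisted by $\lambda_F$ \cite[\S3]{Br}. Consequently
\begin{equation}\label{eq:motive}
\cA^k(X)\cong\bigoplus_F\cA^{k-\lambda_F}(F),
\end{equation}
and $D(X)$ holds if and only if $D(F)$ holds for all $F$.

\subsection{The cut space and its residue formula}
For $r\ge1$ let
\[
E_r=\big(X\times(\mathbb A^{r+1}\setminus0)\big)/G
\]
be the Zariski locally trivial $X$-bundle over $\PP^r$ in which $x$ becomes the hyperplane class of the base. It is an algebraic cut of $X\times\mathbb A^r$ in the sense of Edidin and Graham \cite{EG1}. Over $\mathbb C$ it is Lerman's symplectic cut \cite{Le} of $X\times\mathbb C^r$, taken at a level beyond the moment image of $X$. It is also one of Totaro's approximations to the Borel construction \cite{To}, so every equivariant class on $X$ defines a class on $E_r$.

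The variety $E_r$ is smooth of dimension $d+r$, and it is closed in the bundle of lines in $\bigoplus V_\mu\otimes\cO(-\mu)$. Since all $\mu$ are positive, \emph{the same class $h$ is ample on $E_r$ for every $r$.}

Let $a$ be an equivariant Chow class on $X$ of degree $d+r$. Its equivariant integral over $X$ is $x^r\int_{E_r}a$. The localization theorem \cite{EG2} therefore gives
\begin{equation}\label{eq:res}
\int_{E_r}a=\operatorname*{Res}_{x=0}\frac{dx}{x^{r+1}}\sum_F\int_F\frac{a|_F}{e(\nu(F))}
=\sum_F\int_F\frac{a|_F}{e(\nu(F))}\bigg|_{x=1}.
\end{equation}
This is the residue formula of \cite{JK,GK} for the quotient $E_r$.

\section{Signatures}\label{sec:sig}

The first two lemmas of this section are familiar in other forms; compare \cite{It,AHK}. We include proofs because we need equivalences and not only implications.

\subsection{Strings}
Let $A=A^0\oplus\dots\oplus A^d$ be a finite-dimensional commutative graded real algebra with $A^0=\RR$, together with a functional $\int$ on $A^d$ for which the pairing $\int\alpha\beta$ is nondegenerate. We extend $\int$ by zero to the other degrees. For $\omega\in A^1$ and $2k\le d$ define $Q^k_\omega$ as before, and let $P^k_\omega\subset A^k$ be the kernel of $\omega^{d-2k+1}$.

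We call $\omega$ a \emph{Lefschetz class} if all $Q_\omega^k$ are nondegenerate and $\int\omega^d>0$. We say that $\omega$ satisfies $(\HR_k)$ if $(-1)^jQ^j_\omega$ is positive definite on $P^j_\omega$ for all $j\le\min(k,d/2)$. It satisfies $(\HR)$ if this holds for all $k$. For a duality subalgebra these terms refer to its real span.

Condition $(\HR_k)$ implies that $\omega^{d-2j}$ is injective on $A^j$ for the same range of $j$, and hence that $Q^j_\omega$ is nondegenerate. Whenever $Q^{j-1}_\omega$ is nondegenerate we have an orthogonal decomposition $A^j=P^j_\omega\oplus\omega A^{j-1}$, and the form on the second summand is $Q^{j-1}_\omega$. Write $\sigma_j$ for the signature of $Q^j_\omega$, with $\sigma_{-1}=0$. Then $(\HR_k)$ holds if and only if, for all $j\le\min(k,d/2)$, the form $Q^j_\omega$ is nondegenerate and
\begin{equation}\label{eq:sig}
\sigma_j-\sigma_{j-1}=(-1)^j(\dim A^j-\dim A^{j-1}).
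\end{equation}
In particular, $(\HR_k)$ is an open condition.

Let $\omega$ be a Lefschetz class and choose an orthogonal basis of each $P^i_\omega$. A basis vector $\gamma\in P^i_\omega$ generates a \emph{string} $\gamma,\omega\gamma,\dots,\omega^n\gamma$, where $n=d-2i$. The algebra $A$ is the orthogonal direct sum of these strings. The \emph{sign} of the string is the sign of $(-1)^i\int\gamma^2\omega^n$. Thus $(\HR)$ says that all strings are positive.

\begin{lemma}\label{lem:tensor}
If $\omega$ and $\omega'$ are Lefschetz classes of $A$ and $A'$, then $\omega+\omega'$ is a Lefschetz class of $A\otimes A'$. It satisfies $(\HR)$ if and only if both $\omega$ and $\omega'$ do.
\end{lemma}

\begin{proof}
Up to a shift of degree and a nonzero scalar in the pairing, the tensor product of two strings is $H^*(\mathbb{CP}^n\times\mathbb{CP}^{n'},\RR)$ with its standard K\"ahler class. By the classical Hodge--Riemann relations it splits into strings, each of which has the product of the two given signs. The strings generated by $1\in A$ and $1\in A'$ are positive, so both assertions follow.
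\end{proof}

\subsection{Fibrations}
Let $B\subset C$ be algebras of the above kind. Assume that $C$ is a free graded $B$-module, and that $\Phi=C/B^{>0}C$ is again of the above kind. Write $\bar\varphi$ for the image of $\varphi\in C$ in $\Phi$, and assume that $\int_C\beta\varphi=\int_B\beta\int_\Phi\bar\varphi$ when $\beta\in B$ has top degree.

\begin{lemma}\label{lem:fib}
Let $y\in B^1$ and $h\in C^1$, and suppose that $y$ and $\bar h$ are Lefschetz classes of $B$ and $\Phi$. For all sufficiently large $b$, the class $h+by$ satisfies $(\HR)$ on $C$ if and only if $y$ satisfies it on $B$ and $\bar h$ satisfies it on $\Phi$.
\end{lemma}

\begin{proof}
Choose a graded linear section $s:\Phi\to C$ with $s(1)=1$, and identify $B\otimes\Phi$ with $C$ by
$\beta\otimes\varphi\mapsto b^{\deg\beta}\beta s(\varphi)$.
The differences $s(\varphi)s(\varphi')-s(\varphi\varphi')$ and $h-s(\bar h)$ lie in $B^{>0}C$. So, as $b\to\infty$, the product of $C$ tends to that of $B\otimes\Phi$, and $h+by$ tends to $y+\bar h$. The two integrals agree up to a positive factor. The limit class is Lefschetz by Lemma~\ref{lem:tensor}. Hence for large $b$ the forms $Q^j_{h+by}$ are nondegenerate and have the signatures of the limit forms. Now apply \eqref{eq:sig} and Lemma~\ref{lem:tensor}.
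\end{proof}

\subsection{The exponential form}
One more form will appear, as a limit, in Section~\ref{sec:loc}. We use the convention $1/i!=0$ for $i<0$.

\begin{lemma}\label{lem:hankel}
For $0\le j\le n$, the matrix $\big(1/(n-a-a')!\big)_{0\le a,a'\le j}$ is nondegenerate and has signature $\sum_{a=0}^j(-1)^a$.
\end{lemma}

\begin{proof}
Multiply row $a$ by $(n-a)!$. The entry in column $a'$ becomes the value at $z=n-a$ of the monic polynomial $z(z-1)\cdots(z-a'+1)$. The resulting determinant is a Vandermonde determinant, equal to $\prod_{a<a'}(a-a')$, and its sign is $(-1)^{j(j+1)/2}$. This applies to every leading principal minor, so the ratio of the minors of sizes $a+1$ and $a$ has sign $(-1)^a$.
\end{proof}

\section{Changing the polarization}\label{sec:pol}

\subsection{Cutting along a complete intersection}\label{sec:W}
Let $A$ be a duality subalgebra on $X$. Fix $k$ with $1\le k\le d/2$, and put
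\[
m=d-2k,\qquad c=d-k\ge k .
\]
Let $D_1,\dots,D_c$ be general very ample divisors with classes in $A^1$, and let $Z$ be their intersection. It is smooth and connected of dimension $k$. By repeated use of Lemma~\ref{lem:deligne}(2), the image $A_Z$ of $A$ in $H^*(Z)$ is a duality subalgebra.

Let $W$ be the blow-up of $X\times\PP^1$ along $Z\times\{0\}$. Over $\mathbb C$ this is the symplectic cut which removes a tubular neighbourhood of the centre. Let $f$ be the class of a fibre of $W\to\PP^1$, and let $\xi$ be minus the class of the exceptional divisor. Then
\begin{equation}\label{eq:rel}
f^2=f\xi=0,\qquad (f+\xi)\prod_{i=1}^c(D_i+\xi)=0 .
\end{equation}
The last relation holds because the strict transforms of $X\times\{0\}$ and of the $D_i\times\PP^1$ have no common point.

For $\gamma\in A$ and $a\ge1$, the class $\gamma\xi^a$ depends only on $\gamma|_Z$. By \cite[Corollary 4.2.2]{Fu},
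\begin{equation}\label{eq:segre}
\int_W\gamma\xi^a=-\int_Z\gamma\, s_{a-c-1},\qquad\text{where }\sum_i s_i=\prod_{i=1}^c(1+D_i)^{-1}.
\end{equation}
Here $s_0=1$, and $s_i=0$ for $i<0$.

By \eqref{eq:rel}, the space
\[
B=A+Af+\sum_{a=1}^cA_Z\,\xi^a
\]
is a subalgebra of $\cA(W)$. By \eqref{eq:rel} and \eqref{eq:segre}, the last sum is orthogonal to $A+Af$. The pairing of $A_Z\xi^a$ with $A_Z\xi^{a'}$ vanishes for $a+a'\le c$, and it is minus the pairing of $A_Z$ for $a+a'=c+1$. Hence all the sums are direct, and $B$ is a duality subalgebra on $W$.

In degree $k$ we have
\[
B^k=A^k\oplus A^{k-1}f\oplus J,\qquad J=\bigoplus_{a=1}^kA_Z^{k-a}\xi^a .
\]
Let $\omega\in A^1_\RR$, let $\varepsilon,b>0$, and put $\Lambda=\omega+bf+\varepsilon\xi$. Then
\[
\Lambda^{m+1}=(\omega+\varepsilon\xi)^{m+1}+(m+1)b\,\omega^mf.
\]
So the value of $Q^k_\Lambda$ on $\alpha+\beta f+u$, with $u\in J$, is
\begin{equation}\label{eq:QW}
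(m+1)b\int_X\alpha^2\omega^m+2\int_X\alpha\beta\,\omega^{m+1}-\Psi(\alpha|_Z+u).
\end{equation}
Here $\Psi$ is the quadratic form on the space $A_Z^k\oplus J$ of degree $k$ elements of the polynomial ring $A_Z[\xi]$ defined by
\[
\Psi(v)=\phi\big(v^2(\omega+\varepsilon\xi)^{m+1}\big),\qquad \phi(\gamma\xi^a)=\int_Z\gamma\,s_{a-c-1}\quad(a\ge0).
\]
Two features of \eqref{eq:QW} matter. The form $\Psi$ does not depend on $b$. And $A^k_Z$ is one-dimensional, so $\alpha$ enters $\Psi$ only through the number $\int_Z\alpha$.

\begin{lemma}\label{lem:schur}
Suppose that $\omega|_Z$ satisfies $(\HR)$ on $A_Z$. Then, for all small $\varepsilon>0$, the form $\Psi$ is nondegenerate on $J$, and $(-1)^k\Psi$ is positive definite on the line orthogonal to $J$.
\end{lemma}

\begin{proof}
Put $\eta=\varepsilon\xi$, and use $\eta$ in place of $\xi$ to write down a basis. As $\varepsilon\to0$, the form $\varepsilon^{-c-1}\Psi$ tends to the form $\Psi_0=Q^k_{\omega+\eta}$ of the algebra
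\[
A_Z\otimes\RR[\eta]/(\eta^{c+2}),
\]
whose top degree is $d+1$. Division by $\eta$ identifies the restriction $\Psi_0|_J$ with the form $Q^{k-1}_{\omega+\eta}$ of the algebra
\[
A_Z\otimes\RR[\eta]/(\eta^{c}),
\]
whose top degree is $d-1$.

By Lemma~\ref{lem:tensor}, $\omega+\eta$ satisfies $(\HR)$ on both algebras, so both forms are nondegenerate. Since $k\le c$, formula \eqref{eq:sig} gives their signatures as
\[
\sum_{i=0}^{k}(-1)^i\dim A_Z^i\qquad\text{and}\qquad\sum_{i=0}^{k-1}(-1)^i\dim A_Z^i .
\]
The difference is $(-1)^k$. This proves the assertion for $\Psi_0$, and hence for $\Psi$ when $\varepsilon$ is small.
\end{proof}

\subsection{A uniform estimate}
We now apply Deligne's theorem on $W$ and let $b$ vary.

\begin{prop}\label{prop:est}
Let $\omega_0\in K(A)$, and suppose that $\omega_0|_Z$ satisfies $(\HR)$ on $A_Z$. There are a neighbourhood $U$ of $\omega_0$ and a constant $C>0$ with the following property. If $\omega\in U$ is rational and $(-1)^kQ^k_\omega$ is positive definite on $P^k_\omega$, then
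\begin{equation}\label{eq:est}
\Big(\int_Z\alpha\Big)^2\le C\,(-1)^kQ^k_\omega(\alpha,\alpha)\qquad\text{for all }\alpha\in P^k_\omega .
\end{equation}
\end{prop}

\begin{proof}
Fix a rational $\varepsilon>0$ so small that $\omega_0+f+\varepsilon\xi$ is ample on $W$ and the conclusion of Lemma~\ref{lem:schur} holds at $\omega_0$. Both properties persist for $\omega$ in a neighbourhood $U$ of $\omega_0$.

For $\omega\in U$ and $\alpha\in A^k_\RR$, there is a unique $u(\alpha)\in J_\RR$ such that $\alpha|_Z+u(\alpha)$ is $\Psi$-orthogonal to $J$. Write $l(\alpha)=\int_Z\alpha$. Then
\[
\Psi\big(\alpha|_Z+u(\alpha)\big)=(-1)^k\kappa(\omega)\,l(\alpha)^2,
\]
where $\kappa$ is a positive continuous function which takes rational values at rational points. After shrinking $U$ we have $\kappa\ge\kappa_0>0$.

Let $\omega\in U$ be as in the statement, and let $b\ge1$ be rational. Since $f$ is nef, $\Lambda$ is ample, so $Q^k_\Lambda$ is nondegenerate by Lemma~\ref{lem:deligne}(1). Split off the nondegenerate subspace $J$ in \eqref{eq:QW}. We find that the form
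\begin{equation}\label{eq:red}
(m+1)b\,Q^k_\omega(\alpha,\alpha)-(-1)^k\kappa(\omega)\,l(\alpha)^2+2\int_X\alpha\beta\,\omega^{m+1}
\end{equation}
on $A^k\oplus A^{k-1}$ is nondegenerate.

Let $q=(-1)^kQ^k_\omega$. We claim that
\[
q_b=(m+1)b\,q-\kappa(\omega)\,l^2
\]
is nondegenerate on $P^k_\omega$. Suppose that $\alpha\in P^k_\omega$ lies in its kernel. The linear functional $q_b(\alpha,\cdot)$ on $A^k_\RR$ then vanishes on the kernel of $\omega^{m+1}$. By duality it equals $-(-1)^k\int_X(\,\cdot\,)\,\beta\,\omega^{m+1}$ for some $\beta\in A^{k-1}_\RR$. The pair $(\alpha,\beta)$ lies in the kernel of \eqref{eq:red}, so $\alpha=0$. This proves the claim.

Let $v\in P^k_\omega$ be the rational vector such that $l=q(v,\cdot)$ on $P^k_\omega$. If $v\ne0$, then $v$ lies in the kernel of $q_b$ for
\[
b=\frac{\kappa(\omega)\,q(v,v)}{m+1}.
\]
This number is rational, so by the claim it is less than $1$. In all cases, then, $q(v,v)<(m+1)/\kappa_0$. The Cauchy--Schwarz inequality gives \eqref{eq:est} with $C=(m+1)/\kappa_0$.
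\end{proof}

\subsection{Algebras generated by divisors}
First observe how $(\HR_k)$ behaves under restriction.

\begin{lemma}\label{lem:restrict}
In the situation of Lemma~\ref{lem:deligne}(2), if $D$ satisfies $(\HR_k)$ on $A$, then $D|_Y$ satisfies $(\HR_k)$ on $A_Y$.
\end{lemma}

\begin{proof}
Let $2j\le d-1$. By Lemma~\ref{lem:deligne}, restriction is a bijection $A^j\to A^j_Y$. It identifies the two forms $Q^j_D$ and the two subspaces $P^j_D$.
\end{proof}

\begin{prop}\label{prop:div}
Let $A$ be a duality subalgebra which is generated by $A^1$. If one class in $K(A)$ satisfies $(\HR_k)$, then all classes in $K(A)$ do.
\end{prop}

\begin{proof}
We use induction on $k$, for all pairs $(X,A)$ at once. The case $k=0$ says that ample classes have positive volume. For the inductive step we may assume that $1\le k\le d/2$.

By induction, all of $K(A)$ satisfies $(\HR_{k-1})$. Hence $\omega^{m+1}:A^k_\RR\to A^{d-k+1}_\RR$ is surjective for every $\omega\in K(A)$, and its kernel $P^k_\omega$ depends continuously on $\omega$.

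Let $Z$ be as in Section~\ref{sec:W}. Apply Lemma~\ref{lem:restrict} and the induction hypothesis in turn to $D_1$, to $D_1\cap D_2$, and so on. We find that all of $K(A_Z)$ satisfies $(\HR_{k-1})$. Since $\dim Z=k$ and $\lfloor k/2\rfloor\le k-1$, this is the full condition $(\HR)$. So Proposition~\ref{prop:est} applies at every point of $K(A)$.

Let $\Omega\subset K(A)$ be the nonempty open set on which $(\HR_k)$ holds, and let $\omega_0\in K(A)$ lie in its closure. Then $\omega_0$ is a limit of rational points of $\Omega$. Passing to the limit in \eqref{eq:est} gives, for each $Z$, a constant $C_Z>0$ with
\[
\Big(\int_Z\alpha\Big)^2\le C_Z\,(-1)^kQ^k_{\omega_0}(\alpha,\alpha)\qquad\text{for all }\alpha\in P^k_{\omega_0}.
\]
The algebra $A$ is generated by its very ample classes, so the classes $[Z]$ span $A^{d-k}$. By duality, for each $\alpha\ne0$ the left side is positive for some $Z$. Therefore $\omega_0\in\Omega$. Since $K(A)$ is connected, $\Omega=K(A)$.
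\end{proof}

\subsection{The general case}
We can now prove Theorem~\ref{thm:pol}, where we may assume $d\ge1$. Its hypothesis implies that $A=\cA(X)$ is a duality subalgebra on which $L$ satisfies $(\HR)$. Indeed, $A(X,L)$ gives the primitive decomposition of $\cA(X)$, and $\Hdg(X,L)$ then shows that the pairing is nondegenerate. We must show that all of $K(A)$ satisfies $(\HR)$.

Choose vector bundles $V_1,\dots,V_n$ on $X$ whose Chern classes generate $A$. This is possible because the Chern character identifies $K_0(X)\otimes\QQ$ with the rational Chow ring. Let $X'\to X$ be the fibre product of their complete flag bundles. It is a tower of projective bundles. At each stage the algebra of algebraic classes is a free module over the previous one, on the powers of the relative hyperplane class, and so it is again a duality subalgebra. The algebra $A'=\cA(X')$ is generated by the Chern roots of the $V_i$.

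By Lemma~\ref{lem:fib}, applied at each stage, some ample class on $X'$ satisfies $(\HR)$. By Proposition~\ref{prop:div}, all of $K(A')$ does.

Next we cut $X'$ down to a finite cover of $X$, as in \cite{KV}. Embed $X'$ in a projective space. Containing a given irreducible variety of positive dimension imposes at least $d+1$ conditions on a hypersurface of degree $d$. The fibres of a map to $X$ form a family of dimension $d$. So a general hypersurface of degree $d$ contains no positive-dimensional component of any fibre. Intersecting $X'$ successively with $\dim X'-d$ general such hypersurfaces, we obtain a smooth connected variety $Y$ of dimension $d$ with a finite surjective map $\pi:Y\to X$. By Lemma~\ref{lem:deligne}(2), Lemma~\ref{lem:restrict} and Proposition~\ref{prop:div}, applied after each intersection, all of $K(A'_Y)$ satisfies $(\HR)$.

Now let $\omega\in K(A)$ and $0\ne\alpha\in P^k_\omega$. Since $\pi$ is finite and surjective, $\pi^*\omega$ is ample and $\pi^*\alpha$ is a nonzero element of $P^k_{\pi^*\omega}$. Hence
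\[
(-1)^k\deg(\pi)\,Q^k_\omega(\alpha,\alpha)=(-1)^kQ^k_{\pi^*\omega}(\pi^*\alpha,\pi^*\alpha)>0 .
\]
So $\omega$ satisfies $(\HR)$, and in particular every $\omega^{d-2k}:A^k_\RR\to A^{d-k}_\RR$ is bijective. This proves Theorem~\ref{thm:pol}.\qed

\section{Localization of the Hodge standard conjecture}\label{sec:loc}

A general one-parameter subgroup of $T$ has the same fixed points as $T$. So it suffices to prove Theorem~\ref{thm:loc} for $G=\mathbb G_m$, and we use the notation of Section~\ref{sec:cells}. Either side of the asserted equivalence implies $D(X)$ and $D(F)$ for all $F$. We assume these from now on.

The group $G$ acts on $E_r$ along the fibres, with fixed components $F\times\PP^r$ and the same numbers $\lambda_F$. Applying \eqref{eq:motive} to this action, we see that $D(E_r)$ holds, that $\dim\cA(E_r)=(r+1)\dim\cA(X)$, and that
\begin{equation}\label{eq:dim}
\dim\cA^k(E_r)=\sum_F\ \sum_{j\le k-\lambda_F}\dim\cA^j(F)\qquad(k\le r).
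\end{equation}

\subsection{The choice of the cut}
We keep the class $h$ fixed and make $r$ large.

\begin{prop}\label{prop:large}
For all sufficiently large $r$, the class $h$ satisfies $(\HR)$ on $\cA(E_r)$ if and only if $L|_F$ satisfies $(\HR)$ on $\cA(F)$ for every $F$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:deligne}(1), $L|_F$ is a Lefschetz class of $\cA(F)$. Choose a rational basis of each $\cA(F)$ consisting of strings, and represent its elements by cycles. Let $\Gamma$ be the disjoint union of these bases. For $\gamma\in\Gamma$ let $\delta(\gamma)=\pm1$ be the sign of its string. Let $|\gamma|\le d$ be the degree of the class $\tilde\gamma$ of \eqref{eq:flow}. None of these choices depends on $r$.

Let $r\ge d$, fix $k\le d$, and put $N=d+r-2k$. By \eqref{eq:dim}, the number of $\gamma\in\Gamma$ with $|\gamma|\le k$ is $\dim\cA^k(E_r)$. For such a $\gamma$, lying in $\cA^j(F)$, put
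\[
u_\gamma=\mu_F^{-N/2}\,(N/\mu_F)^{\,j-\frac12\dim F}\ \tilde\gamma\,x^{k-|\gamma|}\ \in\cA^k(E_r)\otimes\RR .
\]
We compute the limit of the Gram matrix of these vectors as $r\to\infty$.

Let $\gamma\in\cA^j(F)$ and $\gamma'\in\cA^{j'}(F')$. By \eqref{eq:res}, the number $Q^k_h(u_\gamma,u_{\gamma'})$ is a sum over the fixed components $F''$. Up to the normalizing factors, the term of $F''$ is
\[
\int_{F''}\frac{\tilde\gamma\,\tilde\gamma'\,(\mu_{F''}+L)^N}{e(\nu(F''))}\bigg|_{x=1}.
\]
After normalization it is bounded by a polynomial in $N$ times
\[
\big(\mu_{F''}/\sqrt{\mu_F\mu_{F'}}\,\big)^N .
\]
By \eqref{eq:flow}, the term vanishes unless either $F''=F=F'$ or $\mu_{F''}^2<\mu_F\mu_{F'}$. In the second case it tends to zero. In the first case it equals
\[
(N/\mu_F)^{j+j'-\dim F}\int_F\gamma\gamma'\,\Big(1+\frac L{\mu_F}\Big)^N\,\frac{e(\nu^-(F))}{e(\nu^+(F))}\bigg|_{x=1}.
\]
Only the power $L^{\dim F-j-j'}$ survives in the limit, and so this expression tends to
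\[
c_F\int_F\gamma\gamma'\exp(L).
\]
Here $c_F$ is the product of the negative weights of $\nu(F)$ divided by the product of the positive weights. Its sign is $(-1)^{\lambda_F}$.

The limit matrix is therefore block diagonal, with one block for each string that has an element with $|\gamma|\le k$. Consider the string $\gamma_0,L\gamma_0,\dots,L^n\gamma_0$, where $\gamma_0\in\cA^i(F)$. Its block is
\[
c_F\int_F\gamma_0^2L^n\cdot\Big(\frac1{(n-a-a')!}\Big)_{a,a'},\qquad 0\le a,a'\le\min(n,\,k-\lambda_F-i).
\]
The scalar in front has sign $\delta(\gamma_0)(-1)^{\lambda_F+i}$. By Lemma~\ref{lem:hankel} the block is nondegenerate, and the element $\gamma=L^a\gamma_0$ contributes
\[
\delta(\gamma_0)(-1)^{\lambda_F+i+a}=\delta(\gamma)(-1)^{|\gamma|}
\]
to its signature.

It follows that, for large $r$ and all $k\le d$, the $u_\gamma$ form a basis of $\cA^k(E_r)\otimes\RR$ and the signature of $Q^k_h$ is
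\[
\sigma_k=\sum_{|\gamma|\le k}\delta(\gamma)(-1)^{|\gamma|}.
\]
By \eqref{eq:dim}, the difference $\dim\cA^k(E_r)-\dim\cA^{k-1}(E_r)$ is the number of $\gamma$ with $|\gamma|=k$. So condition \eqref{eq:sig} in degree $k$ says that $\delta(\gamma)=1$ for all these $\gamma$. For $d<k\le(d+r)/2$ the same difference is zero, so $P^k_h=0$ and there is nothing to check. Thus $h$ satisfies $(\HR)$ exactly when all strings of all the algebras $\cA(F)$ are positive.
\end{proof}

\subsection{From the cut back to the variety}
Fix $r$ as in Proposition~\ref{prop:large}. Since $E_r\to\PP^r$ is Zariski locally trivial, every algebraic class on a fibre $X$ extends to $E_r$. Choose homogeneous extensions $\alpha_i$ of a basis of $\cA(X)$.

The classes $\alpha_ix^a$ with $0\le a\le r$ are linearly independent. Indeed, the pairing of $\alpha_ix^a$ with $\alpha_jx^{a'}$ vanishes for $a+a'>r$, and for $a+a'=r$ it is the nondegenerate pairing of $\cA(X)$. The number of these classes is $\dim\cA(E_r)$. Hence $\cA(E_r)$ is free over $\QQ[x]/(x^{r+1})$, and its quotient by $x$ is $\cA(X)$, with $h$ mapping to $L$. By Lemma~\ref{lem:deligne}(1), $L$ is a Lefschetz class, so Lemma~\ref{lem:fib} applies with $y=x$.

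Let $b$ be a large integer. The following four statements are equivalent:
\begin{enumerate}
\item $L$ satisfies $(\HR)$ on $\cA(X)$;
\item $h+bx$ satisfies $(\HR)$ on $\cA(E_r)$;
\item $h$ satisfies $(\HR)$ on $\cA(E_r)$;
\item $L|_F$ satisfies $(\HR)$ on $\cA(F)$ for every $F$.
\end{enumerate}
The first two are equivalent by Lemma~\ref{lem:fib}. The middle two are equivalent by Theorem~\ref{thm:pol} applied to $E_r$, because $h$ and $h+bx$ are both ample. The last two are equivalent by Proposition~\ref{prop:large}.

By Theorem~\ref{thm:pol}, statement (1) says that $X$ is standard, and statement (4) says that every $F$ is standard. This completes the proof of Theorem~\ref{thm:loc}, and with it the proof of Theorem~\ref{thm:cor}.\qed

\end{document}
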